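# Reaction-Diffusion Fronts in High Dimensions and the Return to Perturbation Theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Particle discreteness slows a Fisher front by an amount of order $1/\ln^2N$, where $N$ is the ratio of the birth rate to the annihilation rate. It has been asked whether this effect persists in high dimensions. We determine the leading velocity shift of the process $A\to A+A$, $A+A\to\emptyset$ on $\mathbb Z^d$, uniformly in $N$, in $d$ and in the direction of propagation. It is the sum of a cutoff term of order $(\ln N+d\ln d)^{-2}$ and a one-loop term of order $(Nd)^{-1}$, both with explicit constants. For an arbitrary transverse Cayley graph, we show that the shift is a power of $1/N$ exactly when the graph is nonamenable, and we find the exponent.

## I. Introduction

A population that diffuses, reproduces and competes invades empty space as a front. The simplest microscopic example consists of random walkers with diffusion constant $D$ that split at rate $\sigma$ and annihilate in pairs at rate $\lambda$. Its mean-field description is the Fisher equation [1], which selects the velocity $2\sqrt{D\sigma}$.

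This velocity is set where the density is low, so it is very sensitive to discreteness. By cutting off the growth term at a density of one particle, Brunet and Derrida [2] were led to

$$v\simeq\sqrt{D\sigma}\Big(2-\frac{\pi^2}{\ln^2N}\Big),\qquad N=\sigma/\lambda. \tag{1}$$

Escudero [3] obtained the cutoff, and hence Eq. (1), from a formal one-loop calculation. He argued that the same cutoff arises in every dimension, and asked whether dimensions above two bring new phenomena or a return to mean field. Pechenik and Levine [4] had expected transverse averaging to reduce the shift, in view of the simulations of Ref. [5].

The rigorous results we know of on this shift concern one dimension. Mueller, Mytnik and Quastel [6] proved Eq. (1) for the noisy Fisher equation, with error $O(\ln\ln N/\ln^3N)$. Bérard and Gouéré [7] proved its analogue for branching walks with selection. The next term was predicted in Ref. [8] and appears in Maillard's limit theorem [9].

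We will prove that on $\mathbb Z^d$, whenever $Nd\to\infty$,

$$\gamma\,(c^*-v)=(1+o(1))\left[\frac{A}{(\ln N+d\ln d)^2}+\frac1{\kappa Nd}\right]. \tag{2}$$

Here $\kappa$ is the dimensionless hopping rate, $c^*$ is the mean-field velocity, and $\gamma$ and $A$ are defined in Eq. (3). At fixed $d$ this is the lattice form of Eq. (1). As $d$ grows, the logarithm is first modified and then overtaken by an ordinary perturbative correction. The precise statements are Theorems 1 and 2 in Sec. V.

## II. The Particle System

We measure time in units of $1/\sigma$ and length in units of the lattice spacing $b$, and we fix $\kappa=D/(\sigma b^2)$. Each particle splits at rate 1. A site with $n$ particles loses a pair at rate $n(n-1)/N$. This is the master equation of Ref. [3]. We consider it in two geometries.

- **Hypercubic.** The sites form $\mathbb Z^d$, with hopping rate $\kappa$ to each neighbor. The coordinate along a unit vector $\mathbf e$ is $x(y)=\mathbf e\cdot y$.
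- **Product.** The sites form $\mathbb Z\times G$, where $G$ is a Cayley graph of a finitely generated group. The hopping rates are $\kappa$ along $\mathbb Z$ and $\kappa_\perp>0$ along each edge of $G$, and $x$ is the first coordinate.

In both cases the hops $h$ and their rates $\kappa_h$ satisfy $|x(h)|\le1$ and $\sum_h\kappa_hx(h)^2=2\kappa$. We write $p_t(y,y')$ for the transition probability of one walker, and $p_t(y)$ when it starts at the origin.

Let $k(\theta)=\sum_h\kappa_h[\cosh(\theta x(h))-1]$, and define

$$c^*=\min_{\theta>0}\frac{1+k(\theta)}\theta=\frac{1+k(\gamma)}\gamma,\qquad a=\gamma^2k''(\gamma),\qquad A=\frac{\pi^2a}2. \tag{3}$$

The numbers $\gamma$ and $a$ lie between positive constants that depend only on $\kappa$. As $\kappa\to\infty$ we have $\gamma\sqrt\kappa\to1$, $c^*/\sqrt\kappa\to2$ and $A\to\pi^2$, which are the coefficients of Eq. (1).

Put $\zeta(y,t)=\gamma(x(y)-c^*t)$. Then

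$$q_t(y)=e^{t}p_t(y)\,e^{\zeta(y,t)}$$

is the law of a biased walk $Y_t$, and $S_t=\zeta(Y_t,t)$ is centered. For complex $|\theta|\le2$,

$$\mathbb E\,e^{\theta S_t}=\exp\big(t\,[a\theta^2/2+O(|\theta|^3)]\big), \tag{4}$$

with a constant that depends only on $\kappa$.

We start from a Poisson number of particles at the origin, and let $X_t$ be the largest value of $x$ among the particles. Consider $\mathbb P(X_t\ge ct\mid\text{alive at }t)$ as $t\to\infty$. Let $\underline v$ be the supremum of the $c$ for which it tends to 1, and $\overline v$ the infimum of the $c$ for which it tends to 0. A statement about $v$ means that statement for both $\underline v$ and $\overline v$.

Thus $t\to\infty$ is always taken first. All other limits refer to an arbitrary sequence of models, and we pass to subsequences when convenient. Constants $C,c_1,c_2$ do not depend on $N$, $d$ or $\mathbf e$.

We use three known tools.

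**Thinning.** In the *logistic process*, particles hop as before, split at rate 2, and die at rate $1+(n-1)/N$ on a site holding $n$ particles. Athreya and Swart [10, Corollary 3] proved the following. If the annihilating system is initially an independent $\frac12$-thinning of the logistic one, the same holds in law at each later time. We therefore work with the logistic process, started with twice the Poisson intensity.

**Comparison.** Give each site $y$ and each level $l\ge1$ Poisson clocks for hops (rates $\kappa_h$), birth (rate 2) and death (rate $1+2(l-1)/N$). A clock acts only if $n_y\ge l$. This realizes the logistic process and preserves the order of configurations. Hence any additional non-anticipating removal of particles gives a stochastically smaller population. In particular, the descendants of one particle in a larger population are dominated by a logistic process started from that particle alone.

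**The spine formula** [11]. The *free process* has splitting rate 2 and death rate 1. Start it from one particle, and take the expected sum, over the particles alive at time $t$, of $e^\zeta$ times any nonnegative function of the particle and the family tree. The result is the expectation of that function in the following system. A marked particle, the spine, follows $Y$, never dies, and emits independent free processes at rate 4.

## III. Perturbation Theory

Start the logistic process from one particle, and set

$$m_t(y)=\mathbb E\,n_y(t),\qquad \nu_t(y)=m_t(y)e^{\zeta(y,t)}.$$

Jensen's inequality bounds the reaction term in the equation for $m$ by $m(N+1-m)/N$. Together with comparison to the free process, this gives

$$\nu_t\le q_t,\qquad m_t\le N+1. \tag{5}$$

**Lemma 1.** *Let $0\le\alpha<1$ and $F(t)=\sum_y\nu_t(y)e^{-\alpha\zeta(y,t)}$. If $F(T)\le1$, then $\gamma(c^*-\overline v)\ge-T^{-1}\ln F(T)$.*

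*Proof.* By comparison, $F(t+s)\le F(t)F(s)$, and $F$ is locally bounded. The probability of a particle with $\zeta\ge-\delta t$ is at most a constant times $e^{(1-\alpha)\delta t}F(t)$. This tends to zero if $\delta<-T^{-1}\ln F(T)$. Conditioning on being alive is harmless, because Proposition 4 gives survival with positive probability in all our applications. ∎

The total weight $Z(t)=\sum_y\nu_t(y)$ obeys

$$Z'=-\Pi/N,\qquad \Pi(t)=\sum_ye^{\zeta(y,t)}\,\mathbb E\,n_y(n_y-1). \tag{6}$$

Define

$$M_t(\beta)=\mathbb E\big[(e^tp_t(Y_t))^\beta\big].$$

The spine formula and comparison give

$$\Pi(t)\le4\int_0^tM_s(1)\,ds, \tag{7}$$

with equality for the free process. This integral is the one-loop diagram. On $\mathbb Z^d$ only its short-time part will contribute.

**Lemma 2.** *On $\mathbb Z^d$, let $r(s)=\frac1{2\pi}\int_{-\pi}^\pi e^{-2\kappa s(1-\cos u)}du$. Then*

$$\max_yq_s(y)\le r(s)^d,\qquad M_s(1)\le e^{Cs}r(2s)^d,\qquad r(s)\le(1+c_1s)^{-1/2}. \tag{8}$$

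*If $d\to\infty$ and $Nd\to\infty$, then*

$$4\int_0^1M_s(1)\,ds\le\frac{1+o(1)}{\kappa d},\qquad -\ln Z(1)\ge\frac{1-o(1)}{\kappa Nd}. \tag{9}$$

*Proof.* The probability law proportional to $p_s(y)e^{\theta x(y)}$ has a Fourier transform of modulus

$$\exp\Big[-2\kappa s\sum_j\cosh(\theta\mathbf e_j)(1-\cos u_j)\Big].$$

Fourier inversion at $\theta=\gamma$ gives the first bound in (8). Plancherel's identity at $\theta=\gamma/2$ gives the second, since $M_s(1)=e^{(2-\gamma c^*)s}\sum_yp_s(y)^2e^{\gamma x(y)}$. The third follows from $r<1$, $r(s)=1-2\kappa s+O(s^2)$ and $r(s)=O(s^{-1/2})$. Rescaling $s$ by $d$ and using dominated convergence gives the first part of (9).

By (6) and (7), $\Pi=o(1)$ and $Z=1-o(1)$ on $[0,1]$. Let $U(t)=\sum_ye^\zeta\,\mathbb P(n_y\ge2)$. A site goes from one particle to two at rate at least 2, and from two to one at rate $4\kappa d+2+2/N$. Since $\mathbf 1_{n=1}\ge n-n(n-1)$,

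$$U'\ge2(Z-\Pi)-(4\kappa d+C+2/N)\,U.$$

As $1/N=o(d)$, we obtain $\Pi\ge2U\ge(1-o(1))/(\kappa d)$ on $[d^{-1/2},1]$. Integrating (6) completes the proof. ∎

## IV. Front Propagation

We now bound the velocity from both sides. Both bounds hold in either geometry.

### A. Upper bound

The descendants of one particle reach a limited number of sites, and each site holds a limited number of them. Consequently, lines of descent along which $\zeta$ falls far carry almost no weight.

**Proposition 3.** *Let $L\to\infty$. Suppose that for every sequence of times $t$ of order $L^2$ there are sets $B_t$ with*

$$\mathbb P(Y_t\notin B_t)\to0,\qquad (N+1)|B_t|\le e^{(1+o(1))L}. \tag{10}$$

*Then $\gamma(c^*-\overline v)\ge(1-o(1))(A/L^2+\vartheta)$, where $\vartheta=-\ln Z(1)\ge0$.*

*Proof.* If $\vartheta L^2\to\infty$, use Lemma 1 with $T=1$ and $\alpha=0$. We may therefore assume $\vartheta=O(L^{-2})$.

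Let $\hat S$ be the discrete-time walk whose step is $\zeta(y,1)$, with $y$ drawn from $e^\vartheta\nu_1$. The measure $q_1-\nu_1$ lies between $0$ and $q_1$ and has mass at most $\vartheta$. By Hölder's inequality and (4), the step has mean $O(\vartheta^{3/4})=o(1/L)$ and variance $a+o(1)$. It also has uniformly bounded exponential moments near zero.

Fix $\eta,u,t_0>0$ and an integer $J$. Put $L'=(1+\eta)L$ and $\alpha=u/L'$. Choose integer times $t_i=it_1$, $0\le i\le J$, indexed so that the grid starts at time zero and ends at $T=Jt_1\sim t_0L'^2/a$. We split $F(T)$ according to whether $\zeta$ falls by at least $L'$ along the ancestral line between some two grid times.

For a fall over a duration $t$, Eqs. (4), (5), (10) and the Cauchy–Schwarz inequality give

$$\sum_{y:\,\zeta\le-L'}\nu_t(y)e^{-\alpha\zeta}\le(N+1)|B_t|e^{-(1-\alpha)L'}+\big[\mathbb Ee^{-2\alpha S_t}\,\mathbb P(Y_t\notin B_t)\big]^{1/2}\to0 .$$

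The periods before and after the fall contribute bounded factors. There are finitely many pairs of grid times, so these lines contribute $o(1)$.

For the other lines we apply comparison at every integer time. They contribute at most

$$e^{-\vartheta T}\,\mathbb E\big[e^{-\alpha\hat S_T};\ \hat S_{s}-\hat S_{t}<L'\text{ for all grid times }s<t\big].$$

Apply the central limit theorem, with uniform integrability supplied by the exponential moments. If $J$ is a sufficiently large power of 2, then eventually

$$e^{\vartheta T}F(T)\le2\,\mathbb E\big[e^{-uB(t_0)};\ B^*(t)-B(t)\le1\text{ for all }t\le t_0\big], \tag{11}$$

where $B$ is a standard Brownian motion and $B^*$ is its running maximum.

Given $0<\omega<\pi$, choose $\varphi=(\pi-\omega)/2$ and $u=\omega\cot\varphi$. By Itô's formula,

$$e^{\omega^2t/2-uB^*}\sin[\omega(B^*-B)+\varphi]$$

is a local martingale. Until $B^*-B$ exceeds 1, the sine is at least its initial value $\sin\varphi$, and $e^{-uB}\le e^ue^{-uB^*}$. Hence the expectation in (11) is at most $e^{u-\omega^2t_0/2}$. For large $t_0$, Lemma 1 yields

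$$\gamma(c^*-\overline v)\ge\vartheta+\frac{a(1-o(1))}{L'^2}\Big(\frac{\omega^2}2-\frac{u+\ln2}{t_0}\Big).$$

Let $t_0\to\infty$, then $\omega\to\pi$ and $\eta\to0$. ∎

### B. Lower bound

Competition can be imposed on the free process as follows. Each particle is *hit* at rate $1/N$ by every other particle on its site. A hit removes it, with its future descendants, provided the other particle has not itself been removed. A line that is never hit is certainly retained.

Define

$$\rho_j=\mathbb E\min\Big\{1,\ \frac4N\int_0^1dt\int_j^{j+1}ds\;e^sp_s(Y_t,Y_{t+s})\Big\},\qquad j=0,1,\dots \tag{12}$$

By conditioning on $Y$, we see that $\rho_j$ bounds the probability that the spine is hit by a family emitted during a given unit time interval, while the age of that family lies in $[j,j+1]$.

**Proposition 4.** *Fix $0<\eta<1/10$ and $K<\infty$. Let $W\to\infty$ and $\tau=\lfloor W^2/\ln^4W\rfloor$. Suppose that*

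$$\sum_{j<2\tau}(j+1)\rho_j\le\frac K{W^2},\qquad \max_yq_\tau(y)\le Ne^{-(1+\eta)W}. \tag{13}$$

*Then, for large $W$, the population survives with positive probability and*

$$\gamma(c^*-\underline v)\le(1+5\eta)\Big(\frac A{W^2}+\rho\Big),\qquad\rho=\sum_{j<2\tau}\rho_j .$$

*Proof.* We maintain a subpopulation in a moving slab of width $W$. Its size is measured by a variant of the exponential-times-sine weight of Refs. [2,12].

*Step 1: the construction.* Put

$$\ell=\frac W{\ln W},\qquad\omega=\frac{(1+\eta)\pi}W,\qquad g=\frac{a\omega^2}2,\qquad w=e^{(1+\eta)W/2}.$$

Then $g\tau$ is of order $\ln^{-4}W$. By (4) and the exponential maximal inequality,

$$\mathbb P\Big(\sup_{t\le2\tau+2}|S_t|>\ell\Big)\le2e^{-c_2\ln^2W}. \tag{14}$$

Let $\phi(z)=\cos\omega z+\eta$ if $|z|\le W/2$ and this value is at least $\ln^{-5}W$. Let $\phi(z)=0$ otherwise. Then

$$\phi(z)\ge\cos\omega z+\eta-\ln^{-5}W\qquad\text{for }|\omega z|\le\pi. \tag{15}$$

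Relative to a center $\zeta_0$, a particle has position $z=\zeta-\zeta_0$ and weight $e^z\phi(z)$. A set of particles is *admissible* if all its weights are positive and their sum lies in $[w,2w]$. Such a set satisfies

$$\sum e^z\le2w\ln^5W. \tag{16}$$

A *round* starts from an admissible set and lasts a time $\tau$. The descendants of one member form a *family*. A line is *tame* as long as its $\zeta$ stays within $\ell$ of its value at the start of the round. We run the logistic dynamics and remove lines when they cease to be tame.

At the end of the round we lower the center by $\varepsilon\tau$, where

$$(1+\eta)(g+\rho)\le\varepsilon\le2(g+\rho).$$

If the remaining weight is at least $w$, we keep an admissible subset. This is possible because each weight is at most $2e^{W/2}\le w$. Otherwise the round fails and we keep nothing.

*Step 2: hits within a family.* For a member at $z$, let $V$ be the final weight of its tame free descendants whose lines are not hit by their own family. These variables are independent for different members.

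By (4), (14) and (15),

$$\mathbb E[\phi(z+\varepsilon\tau+S_\tau);\text{ tame}]\ge(1-g\tau)\phi(z)+\eta g\tau-o(g\tau).$$

The spine is hit by its own family with probability at most $\tau\rho$. On a tame line the final value of $\phi$ is at most $\phi(z)+C/\ln W$. Since $\rho=O(g)$, the term $\eta g\tau$ absorbs all the errors, and

$$\mathbb EV\ge e^{\varepsilon\tau}[1-(g+\rho)\tau]\,e^z\phi(z)\ge(1+\eta g\tau/2)\,e^z\phi(z).$$

The spine formula also gives $\mathbb EV^2\le C\tau e^{2z+\ell}$. By (16), the variance of $\sum V$ is at most $C\tau e^{W/2+\ell}w\ln^5W$. Chebyshev's inequality then gives

$$\mathbb P\Big(\sum V<(1+\eta g\tau/4)\,w\Big)\le e^{-\eta W/4}. \tag{17}$$

*Step 3: hits between families.* For a finite starting set $\mathcal A$ with center $\zeta_0$, let $Q(\mathcal A)$ be the expected sum of $e^{\zeta-\zeta_0}$ over those tame free descendants, at the end of the round, whose lines are hit by another family. This quantity increases with $\mathcal A$. The expected weight lost through such hits is at most $3Q(\mathcal A)$. For admissible $\mathcal A$, Markov's inequality and (17) give

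$$\mathbb P(\text{the round fails})\le e^{-\eta W/4}+C\ln^4W\;Q(\mathcal A)/w. \tag{18}$$

Let $\mathcal A'$ consist of all tame free descendants of an admissible $\mathcal A$ after one round, with the new center. To estimate $\mathbb EQ(\mathcal A')$, we follow a spine that is tame for two rounds. It can be hit in the second round in two relevant ways.

- The hit comes from a branch emitted by the spine in the first round. For ages in $[j,j+1]$, at most $j+1$ unit intervals of emission are possible. The probability is at most $\sum_{j<2\tau}(j+1)\rho_j\le K/W^2$.
- The hit comes from a descendant of another member of $\mathcal A$. Relative to the original center, the spine has $z\ge-W/2-2\ell$. Since $\max q_t$ decreases with $t$, the mean number of such descendants on its site is at most $(\max q_\tau)\,e^{W/2+2\ell}\sum_{\mathcal A}e^z$. Multiplying by $\tau/N$ and using (13) and (16) bounds the probability by $e^{-\eta W/4}$.

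Summing over the members of $\mathcal A$ with (16), we find

$$\mathbb EQ(\mathcal A')\le wW^{-7/4}. \tag{19}$$

*Step 4: many rounds.* Call an admissible set *good* if $Q\le w/W$. Good sets exist, because by (17) and (19) the set $\mathcal A'$ contains one with probability close to 1.

Start from a good set and run $J=\lceil W^{3/2}\rceil$ rounds. By (18) and (19), the probability that some round fails, or that the last set is not good, is at most

$$Je^{-\eta W/4}+C\ln^4W\,\big(W^{-1}+JW^{-7/4}\big)+W^{-3/4}\to0. \tag{20}$$

*Step 5: infinite time.* We finish with a block construction [13], as was done for selection models in Ref. [7]. Let $T=J\tau$ and $\varepsilon_0=(1+2\eta)(g+\rho)$. Since $W/T=o(g)$, both values $\varepsilon=\varepsilon_0\pm W/T$ are allowed.

Start from a good set with center $\zeta_0$. For $i+m$ even, call $(i,m)$ *occupied* if the logistic process contains, at time $mT$, a good set with center $\zeta_0-\varepsilon_0mT+iW$. From that set, run the process for a time $T$ with the original clocks, erasing particles outside the slab

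$$|\zeta-\zeta_0+\varepsilon_0t-iW|\le2W.$$

This confined process stochastically dominates each of the two constructions with $\varepsilon=\varepsilon_0\pm W/T$. By (20), it makes both $(i\pm1,m+1)$ occupied with probability $1-o(1)$.

Slabs with $|i-i'|>4$ use disjoint clocks. A finite-range dependent field with marginals tending to 1 dominates an independent field with density tending to 1 [14]. Applying this level by level, the occupied sites contain the cluster of a supercritical oriented percolation.

Hence, for any $c$ with $\gamma(c^*-c)>\varepsilon_0+W/T$, the number of particles beyond $ct$ tends to infinity with positive probability. Any nonempty configuration produces a translate of a good set in unit time, with probability bounded below. By Lévy's zero-one law, that number therefore tends to infinity almost surely on survival.

After thinning, both $\mathbb P(X_t\ge ct)$ and the probability of being alive converge to the survival probability of the logistic process. Thus $\underline v\ge c$. Finally, $\varepsilon_0+W/T\le(1+5\eta)(A/W^2+\rho)$ for large $W$. ∎

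To check (13) we will use the following estimate. Outside the event in (14) we have $e^sp_s(Y_t,Y_{t+s})\le e^{2\ell}\max q_s$. Therefore, for $j<2\tau$,

$$\rho_j\le\frac4N\int_j^{j+1}\min\{M_s(1),\,e^{2\ell}\max q_s\}\,ds+O(W^{-10}). \tag{21}$$

## V. Velocity Selection

### A. Hypercubic lattices

**Theorem 1.** *Fix $\kappa>0$ and let $L=\ln N+d\ln d$. On $\mathbb Z^d$, as $Nd\to\infty$,*

$$\gamma(c^*-v)=(1+o(1))\Big[\frac A{L^2}+\frac1{\kappa Nd}\Big],$$

*uniformly in $d\ge1$, $N>0$ and the direction $\mathbf e$.*

*Proof.* Note that $L\to\infty$ and $d/L\to0$. If $N<1$, then $d\to\infty$ and eventually $|\ln N|\le\ln d$.

*Upper bound on $\overline v$.* Each coordinate of $Y_t$ has variance at most $Ct$. Let $B_t$ be the $\ell^1$ ball of radius $dL\ln L$ around $\mathbb EY_t$. For $t$ of order $L^2$ it has probability $1-O(1/\ln L)$, and it contains at most $(CL\ln L)^d$ sites. Since

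$$d\ln L=d\ln d+d\ln(L/d)=d\ln d+o(L),$$

condition (10) holds. If $d\to\infty$, Proposition 3 and (9) give the bound. If $d$ stays bounded, then $1/(Nd)=o(L^{-2})$ and Proposition 3 alone suffices.

*Lower bound on $\underline v$.* Fix $\eta$ and take

$$W=\min\{L',\sqrt{Nd}/\eta\},\qquad L'=(1-2\eta)L.$$

By (8),

$$\ln N-\ln\max q_\tau\ge\ln N+(1-o(1))\,d\ln W.$$

Because $\ln W/W$ is decreasing and $L'\ge d$, we have $d\ln W\ge(W/L')\,d\ln d$. If $N\ge1$, we also have $\ln N\ge(W/L')\ln N$. If $N<1$, then $|\ln N|=o(d\ln W)$ and $d\ln d\ge L$. In both cases the right side is at least $(1-o(1))WL/L'\ge(1+\eta)W$. This is the second condition in (13).

For the first condition there are two cases.

If $\ln N\ge L/2$, then (21) gives

$$\sum_{j<2\tau}(j+1)\rho_j\le C\tau^2\big(e^{2\ell}/N+W^{-10}\big)=o(W^{-2}). \tag{22}$$

Otherwise $d\ln d\ge L/2$, so $d\to\infty$ and $\tau^2\le d^5$. We split the integral in (21) into three ranges.

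- On $[0,1]$ we use (9).
- On $[1,d]$ the integrand is at most $e^{Cs}(1+c_1s)^{-d/2}$. This function is log-convex, so its values at the endpoints bound it by $e^{-c_2d}$.
- For $s\ge d$ it is at most $e^{2\ell}(c_1d)^{-d/2}\le e^{-d}$, because $\ell=o(d\ln d)$.

In both cases, therefore,

$$\rho\le\sum_{j<2\tau}(j+1)\rho_j\le\frac{1+o(1)}{\kappa Nd}+o(W^{-2}).$$

Since $Nd\ge\eta^2W^2$, condition (13) holds. Now apply Proposition 4, use $W^{-2}\le L'^{-2}+\eta^2/(Nd)$, and let $\eta\to0$. ∎

For $N\ge2$ the theorem distinguishes three regimes.

| Range | Leading value of $\gamma(c^*-v)$ |
|---|---|
| $d\ln d\ll\ln N$ | $A/\ln^2N$ |
| $d\ln d\gg\ln N$ and $d\ln^2d\ll N$ | $A/(d\ln d)^2$ |
| $d\ln^2d\gg N$ | $1/(\kappa Nd)$ |

### B. General transverse geometry

Now fix $G$ and $\kappa_\perp$, and let $N\to\infty$. Constants may depend on $G$ and $\kappa_\perp$. Let $p^G_t$ be the transverse kernel and $H(t)=-\sum p_t^G\ln p_t^G$ its entropy.

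For $\beta\ge0$, the Chapman–Kolmogorov equation makes $M_t(\beta)$ supermultiplicative in $t$. We can therefore define

$$\mu(\beta)=\lim_{t\to\infty}t^{-1}\ln M_t(\beta),\qquad\beta^*=\sup\{\beta\ge0:\mu(\beta)\le0\}.$$

The function $\mu$ is convex and $\mu(0)=0$.

**Theorem 2.** *On $\mathbb Z\times G$, the shift $\delta=\gamma(c^*-v)$ has the following behavior as $N\to\infty$.*

*(a) Always $\delta\le(1+o(1))A/\ln^2N$. If $H(t)=o(\sqrt t)$, then $\delta\sim A/\ln^2N$.*

*(b) Always $\delta=N^{-\min(1,\beta^*)+o(1)}$, and $\beta^*>0$ if and only if $G$ is nonamenable.*

*(c) If $\beta^*>1$, the one-loop integral converges and $\delta\sim\frac4N\int_0^\infty M_s(1)\,ds$.*

*Proof.* For (a), take $W=(1-2\eta)\ln N$. The estimate (22) and the bound $q_\tau\le1$ verify (13), so Proposition 4 gives the inequality.

If $H(t)=o(\sqrt t)$, put $L=\ln N$. For $t$ of order $L^2$, let $B_t$ consist of the sites with $|x|\le L^3$ and $p^G_t\ge e^{-\sqrt{L(1+H(t))}}$. Then $|B_t|\le e^{o(L)}$, and Markov's inequality gives (10). Proposition 3 completes (a).

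Next we locate $\beta^*$. Put $p=1+\beta$ and factorize the kernel. The law on $\mathbb Z$ tilted by $e^{\gamma x/p}$ has an $\ell^p$ norm that decays only polynomially, so

$$\mu(\beta)=p[1+k(\gamma/p)]-\gamma c^*-R(p),\qquad R(p)=-\lim_{t\to\infty}\frac1t\ln\sum_G(p_t^G)^p. \tag{23}$$

By (3), the expression $p[1+k(\gamma/p)]-\gamma c^*$ is positive for $\beta>0$ and is $O(\beta^2)$ near zero. By Kesten's theorem [15], $\max p^G_t$ decays exponentially exactly when $G$ is nonamenable. In the amenable case $R=0$, so $\beta^*=0$. Otherwise $R(p)\ge c_1\beta$, so $\beta^*>0$, and by convexity $\mu<0$ on $(0,\beta^*)$. In the nonamenable case the second condition in (13) holds for every large $W$, since $\tau/W\to\infty$.

For (c), $M_s(1)$ decays exponentially and $\rho_j\le\frac4N\int_j^{j+1}M_s(1)\,ds$. Proposition 4 with $W=\sqrt N/\eta$, followed by $\eta\to0$, bounds $\delta$ from above.

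Conversely, on a fixed time interval the logistic process converges to the free process, which dominates it. By (6) and (7),

$$Z(T)=1-\frac{4+o(1)}N\int_0^T(T-s)M_s(1)\,ds .$$

Apply Lemma 1 with $\alpha=0$, and then let $T\to\infty$.

It remains to find the exponent when $\beta^*\le1$.

*Upper bound on $\delta$.* If $\beta^*=0$, use (a). Otherwise take $0<\beta<\beta^*$. For $j\ge1$, let $n$ be the number of jumps of $Y$ in $[0,1]\cup[j,j+2]$. Retracing these jumps and using the Chapman–Kolmogorov equation gives

$$p_s(Y_t,Y_{t+s})\le C^{n+1}n!\;p_{j+3}(Y_1,Y_j)\qquad(0\le t\le1,\ j\le s\le j+1).$$

The variable $n$ is Poisson with bounded mean, and it is independent of the increment from $Y_1$ to $Y_j$. Moreover, $\mathbb E(C^nn!)^\beta<\infty$ because $\beta<1$.

Using $\min(1,u)\le u^\beta$ and $q_{j-1}\le Cq_{j+3}$ in (12), we obtain $\rho_j\le CN^{-\beta}M_{j+3}(\beta)$. Also $\rho_0\le C/N$. Since $\mu(\beta)<0$, it follows that $\sum_j(j+1)\rho_j\le CN^{-\beta}$. Proposition 4 with $W=N^{\beta/2}$ gives $\delta\le CN^{-\beta}$.

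*Lower bound on $\delta$.* Take $\beta>\beta^*$, and choose $s$ with $M_s(\beta)>1$. The variables

$$\xi_i=\ln\big[e^sp_s(Y_{(i-1)s},Y_{is})\big]$$

are independent, identically distributed and at most $s$. Under the law tilted by $e^{\beta\xi}/M_s(\beta)$ they have positive mean, by convexity. Under that law their sum exceeds $\ln(2N+2)$ within $C\ln N$ steps with probability at least $1/2$, and the overshoot is at most $s$.

Undoing the tilt, this event has probability at least $c_1N^{-\beta}$. Since $e^{js}p_{js}(Y_{js})\ge e^{\xi_1+\dots+\xi_j}$, there is a deterministic $T\le C\ln N$ with

$$\mathbb P\big(e^Tp_T(Y_T)\ge2(N+1)\big)\ge c_2N^{-\beta}/\ln N .$$

On these sites $\nu_T\le q_T/2$, by (5). Lemma 1 gives $\delta\ge N^{-\beta}/(C\ln^2N)$. Letting $\beta\to\beta^*$ in both bounds proves (b). ∎

As an example, let $G$ be the Bethe lattice of degree $z\ge3$. The heat kernel estimates of Ref. [16] give, for $1\le p\le2$,

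$$R(p)=p\kappa_\perp\big[z-(z-1)^{1/p}-(z-1)^{1-1/p}\big].$$

By (23), case (c) occurs exactly when

$$\kappa_\perp\big(z-2\sqrt{z-1}\big)>1+k(\gamma/2)-\gamma c^*/2 .$$

Below this threshold the exponent is $p-1$, where $p\in(1,2)$ solves

$$1+k(\gamma/p)-\gamma c^*/p=\kappa_\perp\big[z-(z-1)^{1/p}-(z-1)^{1-1/p}\big].$$

Every exponent in $(0,1)$ therefore occurs for some $\kappa_\perp$.

## VI. Conclusions

We have answered the question of Ref. [3] as far as the velocity is concerned. No fixed dimension removes the logarithmic shift or changes its coefficient. However, a cutoff at density $1/N$ is not correct uniformly in $d$. During the relaxation time $L^2$ of the leading edge, a family spreads over about $L^d$ sites, and this replaces $\ln N$ by $\ln N+d\ln d$. Once $d\ln^2d\gg N$, the dominant effect is the annihilation of newborn pairs, which perturbation theory describes.

Compared with Refs. [6,7,9], the gain is the control of dimension and geometry. Our estimates give the leading order only, so they do not resolve the $\ln\ln N$ term of Ref. [8], and the one-dimensional error bound of Ref. [6] is finer than ours. Linear spreading of a different, discrete-time annihilating walk is proved in Ref. [17].

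The varying exponent in Theorem 2 resembles that of semi-pushed waves [18]. There it is caused by cooperative growth, whereas here the mean-field front remains pulled and the cause is geometric. The use of tree approximations and fractional moments has precedents in the theory of directed polymers [19].

Several questions are not settled here. For amenable $G$ whose entropy is not $o(\sqrt t)$, we have only placed the shift between $N^{-o(1)}$ and the Brunet–Derrida value. We have not determined the subpolynomial factors when $0<\beta^*\le1$. The dependence of the roughness of the front on $d$ would need different methods.
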